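\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
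\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\den}{den}

\title{Polynomial bounds for Khintchine recurrence along shifted primes in number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a number field of degree $d$. We construct a probability measure on the elements $\pi-1$, with $\pi$ a prime element of size at most $N$, whose Fourier transform has real part at least $-N^{-c}$ everywhere. This gives a polynomial rate in Khintchine's recurrence theorem along shifted primes. For $K=\Q$ it improves a logarithmic bound of Slijep\v{c}evi\'c. It also shows that a set of integers of $K$ of size at most $N$ with no difference $\pi-1$ has $O(N^{d-c})$ elements, which extends a theorem of Green to every number field. One may prescribe the Frobenius class of $\pi$ in a Galois extension of $K$. For totally positive $\pi$, this is possible exactly when the class lies in the commutator subgroup.
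\end{abstract}

\tableofcontents

\section{Introduction}

Write $D(N)$ for the greatest cardinality of a set $A\subseteq\{1,\dots,N\}$ such that $A-A$ contains no number $p-1$ with $p$ prime. S\'ark\"ozy \cite{Sar} proved in 1978 that $D(N)=o(N)$. His bound was sharpened by Lucier \cite{Luc}, Ruzsa and Sanders \cite{RS}, and Wang \cite{Wang}.

Kamae and Mend\`es France \cite{KMF} related the problem to cosine polynomials. One asks for real coefficients $a_p$ and a small $\epsilon>0$ such that
\begin{equation}\label{eq:cos}
\sum_{p\le N}a_p=1,\qquad \sum_{p\le N}a_p\cos\big(2\pi(p-1)\theta\big)\ge-\epsilon\quad\text{for all }\theta\in\R.
\end{equation}
This is the quantitative \emph{van der Corput property}, and it implies $D(N)\ll\epsilon N$. When all the $a_p$ are nonnegative, it implies more: for any measure-preserving map $T$ of a probability space and any measurable $B$, some prime $p\le N$ satisfies the Khintchine inequality
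\begin{equation}\label{eq:khin}
\mu\big(B\cap T^{-(p-1)}B\big)\ge\mu(B)^2-\epsilon.
\end{equation}
See \cite{MR} for a general study of the signed and nonnegative problems. The best bound we know of for the nonnegative problem is the following \cite{Sli}.

\begin{thmA}[Slijep\v{c}evi\'c, 2013]
One can achieve \eqref{eq:cos} with $a_p\ge0$ and $\epsilon=(\log N)^{-1+o(1)}$.
\end{thmA}

Green \cite{Green} obtained a power saving with coefficients of unrestricted sign.

\begin{thmB}[Green, 2024]
One can achieve \eqref{eq:cos} with $a_p\in\R$ and $\epsilon\ll N^{-c}$, for some $c>0$. In particular, $D(N)\ll N^{1-c}$.
\end{thmB}

Thorner and Zaman \cite{TZ24} made the exponent explicit. A power-saving density bound has since been proved for polynomial differences at prime arguments \cite{OAI}. These results do not supply nonnegative coefficients, and so do not give \eqref{eq:khin}. A power saving in the van der Corput property is also not automatic: for the squares there is none, even with signed coefficients \cite{FLsq}.

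Less is known over number fields. Pandey and Saha \cite{PS} treat polynomial differences. Linear equations have been studied in prime elements \cite{Mit,Kai} and in primes of a given Frobenius class \cite{Kane}. We know of no earlier analogue of Theorem B for prime elements outside $\Q$, or for Frobenius classes in nonabelian extensions.

We prove a power saving with nonnegative coefficients in all of these settings. Let $K$ be a number field of degree $d$ with ring of integers $\OO$, and let $|x|$ be the largest absolute value of a conjugate of $x$. Let $L/K$ be a finite Galois extension with group $G$, and let $C$ be a conjugacy class of $G$. Denote by $\PP$ the set of $\pi\in\OO$ that are positive in every real embedding and generate a prime ideal which is unramified in $L$ with Frobenius class $C$. The choice $L=K$ imposes no Frobenius condition.

\begin{thm}\label{thm:vdc}
Suppose $C\subseteq[G,G]$. There is $c>0$, depending only on $[L:\Q]$, such that for all large $N$ there are numbers $a_\pi\ge0$, indexed by $\pi\in\PP$ with $|\pi|\le N$, for which $\sum_\pi a_\pi=1$ and
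\[
\Re\sum_{\pi}a_\pi\chi(\pi-1)\ge-N^{-c}
\]
for every unitary character $\chi$ of the additive group $\OO$.
\end{thm}

Let $D_\PP(N)$ be the greatest cardinality of a set $A\subseteq\{x\in\OO:|x|\le N\}$ with $(A-A)\cap(\PP-1)=\emptyset$.

\begin{thm}\label{thm:rec}
Suppose $C\subseteq[G,G]$, and let $c$ and $N$ be as in Theorem \ref{thm:vdc}.
\begin{enumerate}
\item For every measure-preserving action $(T_x)_{x\in\OO}$ on a probability space and every measurable $B$, some $\pi\in\PP$ with $|\pi|\le N$ satisfies
\[\mu(B\cap T_{\pi-1}B)\ge\mu(B)^2-N^{-c}\mu(B).\]
\item We have $D_\PP(N)\ll N^{d-c}$.
\end{enumerate}
If instead $C\not\subseteq[G,G]$, then $D_\PP(N)\gg N^d$.
\end{thm}

For $L=K=\Q$ we obtain \eqref{eq:khin} with $p\ll\epsilon^{-1/c}$. The theorem also applies to the Gaussian primes, to the primes $x^2+my^2$ for any fixed $m\ge1$, and to the primes modulo which a given integer polynomial splits. For real quadratic $K$ we show that $D_\PP(N)\gg N$, so there the bound in (2) has the correct shape.

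The proof has two new ingredients. The first is a nonnegative sieve weight whose Fourier coefficients over the shifted primes lie, up to small errors, in a sector around the positive real axis. The second deals with zeros of $L$-functions near $\Re s=1$. We multiply each prime by a factor in $[1/2,3/2]$, chosen so that the weighted primes are \emph{exactly} orthogonal to the nontrivial characters of small conductor. These factors solve a linear system, which is invertible by an estimate in the style of Gallagher \cite{Gal}. This takes the place of the damping construction in \cite{Green}.

\begin{rem}
The recent zero-free half-planes \cite{QRH,CT,Liu} concern characters of finite order. For $K\ne\Q$, the position of a prime element is governed by Hecke characters of infinite order, so those results do not remove the second difficulty. We use them only to exclude exceptional real zeros.
\end{rem}

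\section{Notation}

Put $n=[L:\Q]$ and $V=K\otimes\R=\R^{r_1}\times\mathbb{C}^{r_2}$, with the maximum norm $|\cdot|$. Let $V^+$ be the identity component of $V^\times$. We write $\Nm$ for the absolute norm of an ideal or of an element of $V$. We set $e(s)=e^{2\pi is}$, and $\|s\|$ is the distance from $s$ to $\Z$. Implied constants may depend on $K$, $L$ and fixed test functions. Constants in \emph{exponents}, as in $Y^{O(1)}$, depend only on $n$.

Let $\ip{\theta}{v}=\operatorname{Tr}(\theta v)$, let $\OO^*$ be the lattice dual to $\OO$, and put $\T=V/\OO^*$. For functions $\Phi$ on $\OO$ and $\psi$ on $V$, set
\[
\widehat\Phi(\theta)=\sum_x\Phi(x)e(\ip\theta x),\qquad \widehat\psi(\beta)=\int_V\psi(v)e(\ip\beta v)\,dv.
\]
The letter $\lambda$ always denotes a point of $K/\OO^*$. It has an order $\ord\lambda$ and a denominator $\den\lambda=\{x\in\OO:x\lambda=0\}$, and $\ord\lambda\le\Nm(\den\lambda)$. The major arcs of level $P$ at scale $M$ are
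\[
\fM_M(P)=\{\lambda+\beta:\ \ord\lambda\le P,\ |\beta|\le P/M\}\subseteq\T.
\]

Fix an ideal $\ff$ divisible by $6$ and by the finite conductor of the maximal abelian subextension of $L/K$. Put
\[
\PP_1=\{\pi\in\PP:\pi\equiv1\bmod\ff\},\qquad U=\{u\in\widehat\OO^\times:u\equiv1\bmod\ff\},
\]
where $\widehat\OO=\prod_\fp\OO_\fp$. We give $U$ its Haar probability measure. The character $e(\ip\lambda\cdot)$ extends continuously to $\widehat\OO$, and we define
\[g(\lambda)=\int_Ue(\ip\lambda u)\,du.\]
Fix a smooth $\psi\ge0$ on $V$, of integral $1$, supported in $|v-1|\le1/(10d)$. On this support $v\in V^+$ and $|\log\Nm v|<1/4$.

Finally, fix $\sigma\in C$ and let $E$ be its fixed field. The letter $\vartheta$ denotes a character of $\operatorname{Gal}(L/E)=\langle\sigma\rangle$, viewed as a primitive Hecke character of $E$. Until Section \ref{sec:lower} we assume $C\subseteq[G,G]$.

\section{Exponential sums and Hecke $L$-functions}

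We collect here the known results that we need. The first is the classical bilinear estimate; see \cite[Chapter 13]{IK}.

\begin{lem}[Vinogradov]\label{lem:bilinear}
Suppose $|\gamma-s/r|\le r^{-2}$ with $(s,r)=1$, and $|\alpha_k|,|\beta_l|\le1$. For $M_1,M_2\ge1$,
\[
\Big|\sum_{|k|\le M_1}\sum_{|l|\le M_2}\alpha_k\beta_le(\gamma kl)\Big|^2\ll(M_1M_2)^2\Big(\frac1{M_1}+\frac1{M_2}+\frac1r+\frac r{M_1M_2}\Big)\log2r.
\]
\end{lem}

We use Weyl's inequality in the form given by \cite[Proposition 4.3]{GT12}.

\begin{lem}[Weyl]\label{lem:weyl}
Let $f(l)=\gamma l^k+\cdots$ be a real polynomial of degree at most $k$, where $k\ge1$. Let $I$ be an interval of integers and $0<\delta<1/2$. If $|\sum_{l\in I}e(f(l))|\ge\delta|I|$, then $\|r\gamma\|\le\delta^{-O_k(1)}|I|^{-k}$ for some positive integer $r\le\delta^{-O_k(1)}$.
\end{lem}

Frobenius conditions are detected by Deuring's identity. For $\fp$ unramified in $L$,
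\begin{equation}\label{eq:deuring}
\sum_\vartheta\overline\vartheta(\sigma)\sum_{\Nm_{E/K}\mathfrak P=\fp}\vartheta(\mathfrak P)=\frac{|G|}{|C|}\,1_{\operatorname{Frob}_\fp=C}.
\end{equation}
Indeed, the left side is the value at $\operatorname{Frob}_\fp$ of the class function induced from $|\langle\sigma\rangle|1_{\{\sigma\}}$.

Call a unitary Hecke character \emph{normalized} if its infinity type is trivial on the positive real scalars. Let $\mathcal F(Z)$ be the set of normalized primitive Hecke characters of $E$, of finite or infinite order, whose analytic conductor is at most $Z$.

\begin{thmC}
There are $B_0,c_0>0$, depending only on $n$, such that the following hold for $Z\ge3$. Here $\rho$ runs, with multiplicity, over the nontrivial zeros with $|\Im\rho|\le Z$ of all $L(s,\chi)$ with $\chi\in\mathcal F(Z)$.
\begin{enumerate}
\item Every $\rho$ satisfies $\Re\rho\le1-c_0/\log Z$.
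\item For $y\ge0$, at most $B_0Z^{B_0y}$ of the $\rho$ satisfy $\Re\rho\ge1-y$.
\end{enumerate}
\end{thmC}

Part (1) is the standard zero-free region \cite[Theorem 5.10]{IK}, apart from a possible real zero attached to a real character. That exception does not occur, because Hecke $L$-functions of finite-order characters have no zeros in $\Re s>7/8$. This is contained in the main theorem of Liu \cite{Liu}, which builds on \cite{QRH}; the half-plane $\Re s>31/32$ of \cite{CT} would also suffice. Part (2) is the $\mathrm{GL}_1$ case of the log-free density estimate of Thorner and Zaman \cite{TZ21}.

\section{The van der Corput property and recurrence}

We first derive the two positive assertions of Theorem \ref{thm:rec}, by the spectral argument of \cite{KMF}.

\begin{proof}[Proof of (1) and (2) in Theorem \ref{thm:rec} assuming Theorem \ref{thm:vdc}]
Let $m$ be the spectral measure of $1_B$ on $\T$. Its total mass is $\mu(B)$, and $m(\{0\})\ge\mu(B)^2$. Hence
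\[
\sum_\pi a_\pi\,\mu(B\cap T_{\pi-1}B)=\int_\T\Re\sum_\pi a_\pi e(\ip\theta{\pi-1})\,dm(\theta)\ge\mu(B)^2-N^{-c}\mu(B).
\]
The left side is a convex combination, so (1) follows.

For (2), let $\OO$ act by translation on $\OO/k\OO$ with $k=\lceil4N\rceil$, and let $B$ be the image of $A$. If $|A|>N^{-c}k^d$, then (1) gives $x,x'\in A$ with $x-x'\equiv\pi-1\bmod k$. Since $|x-x'-\pi+1|<k$, this congruence is an equality.
\end{proof}

Let us explain how the $a_\pi$ will be chosen. Modulo a rational prime $q$, the shifted primes miss the class $-1$. Suppose we also remove the class $1$, and give the class $0$ the weight $(1+\alpha)^2$. The nontrivial Fourier coefficients then become proportional to
\[\alpha^2+2\alpha-2\cos(2\pi j/q),\]
which is positive for $\alpha\ge1$. With $\alpha=1$ this is Green's local weight \cite{Green}; see also the computation in \cite[Section 5]{FL}. In those papers the product over $q$ is truncated in a way that introduces negative values.

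We use the square of a short divisor sum instead. This perturbs every local coefficient, and the perturbations could accumulate at denominators with many prime factors. To prevent that, we let $\alpha$ grow as $q$ decreases, taking $\alpha=(\log R/\log q)^{1/4}$ for $q\le R$.

\section{Outline of the proof}

The argument rests on two propositions. The first provides the sieve weight.

\begin{prop}\label{prop:sieve}
There is $\ell=\ell(d)\ge1$ with the following property. For large $R$ there is a function $H(u)=\sum_\lambda h(\lambda)e(\ip\lambda u)\ge0$ on $\widehat\OO$ such that, with
\[\fS(\lambda)=\int_UH(u)e(\ip\lambda{u-1})\,du,\]
we have:
\begin{enumerate}
\item $h$ is supported on $\ord\lambda\le R^{2\ell}$, and $\sum_\lambda|h(\lambda)|\ll R^{5\ell}$;
\item $\fS(0)=1$;
\item for each $\lambda$, either $\fS(\lambda)\ll R^{-1/5}$ or $|\arg\fS(\lambda)|\le\pi/6$.
\end{enumerate}
\end{prop}

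The second provides a weight on the primes whose Fourier transform is known up to a power-saving error.

\begin{prop}\label{prop:primes}
There is $\kappa=\kappa(n)\in(0,1]$ with the following property. For large real $M$ there is a function $\Phi_M\ge0$, measurable in $M$ and supported on $\{\pi\in\PP_1:|\pi|\le2M\}$, such that:
\begin{enumerate}
\item if $\ord\lambda\le M^{1/4}$ and $|\beta|\le M^{-3/4}$, then
\[\widehat\Phi_M(\lambda+\beta)=g(\lambda)\widehat\psi(M\beta)+O(M^{-\kappa});\]
\item if $\theta\notin\fM_M(M^{1/20})$, then $\widehat\Phi_M(\theta)\ll M^{-\kappa}$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:vdc} assuming the propositions above]
Put $R=N^{\kappa/(200\ell)}$. Let $\nu$ be the probability measure on $(0,\infty)$ with density $s^{-1/2}e^{-s}/\Gamma(1/2)$, and define
\[
\Psi(x-1)=H(x)\int_{1/R}^{\log R}\Phi_{sN}(x)\,d\nu(s).
\]
Then $\Psi\ge0$, and $\Psi$ is supported on elements $\pi-1$ with $\pi\in\PP$ and $|\pi|\le N^2$. Every scale $M=sN$ in the integral lies in $[N^{0.99},N^{1.01}]$. We also have $R^{2\ell}\le N^{1/100}$ and $R^{5\ell}M^{-\kappa}\le1/R$. Expanding $H$ gives
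\begin{equation}\label{eq:Psihat}
\widehat\Psi(\theta)=e(-\ip\theta1)\sum_{\lambda'}h(\lambda')\int_{1/R}^{\log R}\widehat\Phi_{sN}(\theta+\lambda')\,d\nu(s).
\end{equation}

If $\theta\notin\fM_N(N^{1/10})$, then none of the points $\theta+\lambda'$ lies in $\fM_M(M^{1/20})$. Hence $\widehat\Psi(\theta)\ll1/R$.

Otherwise $\theta=\lambda+\beta$ with $\ord\lambda\le N^{1/10}$ and $|\beta|\le N^{-9/10}$. Now Proposition \ref{prop:primes}(1) applies to every term of \eqref{eq:Psihat}. Note that
\[e(-\ip\lambda1)\sum_{\lambda'}h(\lambda')g(\lambda+\lambda')=\fS(\lambda),\qquad|\fS(\lambda)|\le1,\]
and that $\nu$ has mass $O(R^{-1/2})$ outside $[1/R,\log R]$. Therefore
\begin{align*}
\widehat\Psi(\theta)&=\fS(\lambda)\int_0^\infty\widehat\psi(sN\beta)\,d\nu(s)+O(R^{-1/2})\\
&=\fS(\lambda)\int_V\psi(v)\big(1-2\pi iN\ip\beta v\big)^{-1/2}dv+O(R^{-1/2}).
\end{align*}
The last integral has modulus at most $1$ and lies in the sector $|\arg z|\le\pi/4$. Since $\pi/6+\pi/4<\pi/2$, Proposition \ref{prop:sieve}(3) shows that $\Re\widehat\Psi(\theta)\ge-O(R^{-1/5})$.

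This lower bound therefore holds for every $\theta$, while $\widehat\Psi(0)=1+O(R^{-1/2})$. The theorem follows on dividing by $\widehat\Psi(0)$ and replacing $N$ by $N^{1/2}$.
\end{proof}

We prove Proposition \ref{prop:sieve} in Section \ref{sec:sieve}, and Proposition \ref{prop:primes} in Sections \ref{sec:correct}--\ref{sec:vino}.

\section{A nonnegative sieve weight}\label{sec:sieve}

We use a smoothly truncated Selberg weight and analyze it by Fourier inversion, as in \cite[Appendix D]{GT10}. Fix a real smooth function $F$, supported in $[-1,1]$, with $F(0)=1$ and
\[F(s)=\int_\R\phi(t)e^{its}\,dt,\qquad\phi(t)\ll\exp(-|t|^{4/5}).\]
Such functions exist by \cite{Ing}. Let $\mathcal S$ be the set of primes $\fp\nmid\ff$ with $\Nm\fp\le R$. For $\fp\in\mathcal S$ put
\[
x_\fp=\frac{\log\Nm\fp}{\log R},\qquad\alpha_\fp=x_\fp^{-1/4},\qquad f_\fp(u)=\alpha_\fp1_{u\equiv1\bmod\fp}-1_{u\equiv2\bmod\fp}.
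\]
As $\Nm\fp\ge5$, we have $1\le\alpha_\fp\le(\log R)^{1/4}$. Letting $\fa$ run over the squarefree products of primes in $\mathcal S$, define
\begin{align*}
H_0(u)&=\Big(\sum_\fa F\Big(\frac{\log\Nm\fa}{\ell\log R}\Big)\prod_{\fp\mid\fa}f_\fp(u)\Big)^2\\
&=\Big(\int_\R\phi(t)\prod_{\fp\in\mathcal S}\big(1+e^{itx_\fp/\ell}f_\fp(u)\big)\,dt\Big)^2.
\end{align*}
Put $\fS_0(\lambda)=\int_UH_0(u)e(\ip\lambda{u-1})\,du$. We will take $H=H_0/\fS_0(0)$.

\begin{proof}[Proof of Proposition \ref{prop:sieve}]
Only ideals with $\Nm\fa\le R^\ell$ contribute, so the frequencies of $H_0$ have order at most $R^{2\ell}$. The Fourier coefficients of $f_\fp$ have absolute sum at most $2\alpha_\fp$. This is at most $\Nm\fp$ for all but $O((\log R)^{1/4})$ primes, so $\prod_{\fp\mid\fa}2\alpha_\fp\le R^{o(1)}\Nm\fa$. The Fourier coefficients of $H_0$ thus have absolute sum at most $R^{4\ell+o(1)}$. Properties (1) and (2) will follow once we know that $\fS_0(0)\ge1/2$.

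Let $\fr$ be the part of $\den\lambda$ coprime to $\ff$. Integrating over one local component of $u$ at a time, we see that $\fS_0(\lambda)=0$ unless $\fr$ is squarefree and $\den\lambda$ divides $\fr\ff$. If $\fr$ has a prime factor of norm greater than $R$, integration at that prime gives $|\fS_0(\lambda)|\le\fS_0(0)/(R-1)$.

In the remaining case,
\begin{equation}\label{eq:euler}
\fS_0(\lambda)=\iint\phi(t)\phi(t')\prod_{\fp\in\mathcal S}\frac{J_\fp(t,t')}{\Nm\fp-1}\,dt\,dt',
\end{equation}
with the following local factors. Fix $\fp$ and drop it from the notation. Write $q=\Nm\fp$, $z=e^{itx/\ell}$, $z'=e^{it'x/\ell}$, and
\[y_1=(1+\alpha z)(1+\alpha z'),\qquad y_2=(1-z)(1-z').\]
The function $(1+zf_\fp)(1+z'f_\fp)$ equals $y_1$ on the class $1$, equals $y_2$ on the class $2$, and equals $1$ elsewhere. Summing over the nonzero classes gives
\[
J=\begin{cases}q-3+y_1+y_2&\text{if }\fp\nmid\fr,\\
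y_1+y_2\zeta-1-\zeta-\overline\zeta&\text{if }\fp\mid\fr,\end{cases}
\]
where $\zeta$ is a root of unity determined by $\lambda$ and $\fp$. Let $J^0=J(0,0)$. This number is positive. If $\fp\nmid\fr$, it equals $m_\fp:=q-3+(1+\alpha)^2\ge q$. If $\fp\mid\fr$, it equals $\alpha^2+2\alpha-2\Re\zeta\ge\alpha^2$.

Put $\tau=(|t|+|t'|)/\ell$ and $\delta=\max(|z-1|,|z'-1|)$. Then $\delta\le\tau x$ and $\delta\le2(\tau x)^{3/4}$. With absolute implied constants,
\[
|y_2|\le2\delta,\qquad|y_1|\le(1+\alpha)^2,\qquad y_1=(1+\alpha)^2+O(\alpha^2\delta),
\]
and also
\[\frac{y_1}{zz'}=(\alpha+\overline z)(\alpha+\overline{z'})=(1+\alpha)^2+O(\alpha\delta).\]
Thus $J=J^0+O(\alpha^2\delta)$ in both cases. Moreover $|J|\le J^0+2\delta$ if $\fp\nmid\fr$, and $|J|=|J/(zz')|\le J^0+O(\alpha\delta)$ if $\fp\mid\fr$. Set $w_\fp=x_\fp$ if $\fp\mid\fr$, and $w_\fp=x_\fp^{1/2}/\Nm\fp$ otherwise. Since $\alpha=x^{-1/4}$, we conclude that
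\begin{equation}\label{eq:local}
\Big|\frac{J_\fp}{J_\fp^0}-1\Big|\ll\tau w_\fp,\qquad\Big|\frac{J_\fp}{J_\fp^0}\Big|\le1+O(\tau^{3/4}w_\fp).
\end{equation}
At most $d$ prime ideals have any given norm, so Mertens' estimate gives
\begin{equation}\label{eq:mertens}
\sum_{\fp\in\mathcal S}\frac{x_\fp^{1/2}}{\Nm\fp}\ll_d1.
\end{equation}

\textbf{Case 1.} $\Nm\fr\le R$. Here $\sum_{\fp\mid\fr}x_\fp\le1$, so $\sum_\fp w_\fp\ll_d1$. By \eqref{eq:local}, there is $B=B(d)$ such that
\[
\Big|\prod_{\fp\in\mathcal S}\frac{J_\fp}{J_\fp^0}-1\Big|\le\min\big(e^{B\tau}-1,\ 1+e^{B\tau^{3/4}}\big).
\]
Because $3/4<4/5$, dominated convergence shows that the integral of the right side against $|\phi(t)\phi(t')|$ tends to $0$ as $\ell\to\infty$. Fix $\ell=\ell(d)$ so that this integral is at most $1/2$. As $\int\phi=1$, formula \eqref{eq:euler} becomes
\[\fS_0(\lambda)=(1+\varepsilon)\prod_{\fp\in\mathcal S}\frac{J^0_\fp}{\Nm\fp-1},\qquad|\varepsilon|\le\frac12.\]
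Hence $|\arg\fS_0(\lambda)|\le\pi/6$. Taking $\lambda=0$, we also obtain
\begin{equation}\label{eq:mass}
\fS_0(0)\ge\frac12\prod_{\fp\in\mathcal S}\frac{m_\fp}{\Nm\fp-1}\ge\frac12.
\end{equation}

\textbf{Case 2.} $\Nm\fr>R$. For every $\fp$, the triangle inequality over the nonzero classes gives $|J|\le q-3+|y_1|+|y_2|$. Thus
\[|J|/m_\fp\le1+O(\tau^{3/4}x^{1/2}/q).\]
If $\fp\mid\fr$ and $q\ge(\log R)^{3/4}$, then $|J|\ll\alpha^2\le q^{2/3}$, and so $|J|/m_\fp\le q^{-1/4}$ for large $R$. The norms of all primes with $q<(\log R)^{3/4}$ have product $R^{o(1)}$. By \eqref{eq:euler}, \eqref{eq:mertens} and \eqref{eq:mass},
\[|\fS_0(\lambda)|\le R^{-1/4+o(1)}\fS_0(0).\]
This establishes (3).
\end{proof}

\section{Correcting the weights of the primes}\label{sec:correct}

From now on $M$ is large and $X=M^d$. Let $\mathcal U$ be the group of totally positive units congruent to $1$ modulo $\ff$. Let $\Delta\subseteq V^+\times U$ be generated by the diagonal copy of $\mathcal U$ and by $(e^{1/d},1)$. By the unit theorem, $\Delta$ is discrete and
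\[\Gamma=(V^+\times U)/\Delta\]
is compact.

A character of $\Gamma$ has the form $\xi(v,u)=\xi_\infty(v)\xi_f(u)$, where $\xi_\infty(\exp w)=e(\ip{\tau_\xi}w)$ for some $\tau_\xi\in V$. Let $\fq_\xi$ be the largest ideal contained in $\ff$ such that $\xi_f(u)$ depends only on $u\bmod\fq_\xi$. Define the \emph{height} of $\xi$ by
\[\|\xi\|=\Nm(\fq_\xi\ff^{-1})(1+|\tau_\xi|).\]
Then $\|\overline\xi\|=\|\xi\|$ and $\|\xi\eta\|\le\|\xi\|\|\eta\|$. Once $\xi_f$ is given, $\tau_\xi$ lies in a coset of a fixed lattice in $V$. It follows that there are $O(Z^{d+2})$ characters of height at most $Z$.

For $x\in\OO\cap V^+$, put $\xi[x]=\xi_\infty(x/M)\xi_f(x\bmod\fq_\xi)$ if $x\equiv1\bmod\ff$ and $x$ is coprime to $\fq_\xi$. Otherwise put $\xi[x]=0$. This function is invariant under $\mathcal U$. The primes $\pi$ below have norm $\asymp X$, and all moduli have much smaller norm, so $(\xi\eta)[\pi]=\xi[\pi]\eta[\pi]$.

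Fix a smooth $\omega\ge0$, supported in $[-3/4,3/4]$, with $\sum_{j\in\Z}\omega(s+j)=1$. Let $h_\ff$ be the narrow ray class number modulo $\ff$. Set $c_1=h_\ff|G|/(|G^{\rm ab}||C|)$ and
\[
a(\xi)=c_1\sum_{\pi\in\PP_1/\mathcal U}\frac{\log\Nm\pi}{\Nm\pi}\,\omega\Big(\log\frac{\Nm\pi}X\Big)\xi[\pi].
\]
The next lemma is a version of Gallagher's prime number theorem \cite{Gal}. It is the only place where the hypothesis $C\subseteq[G,G]$ is used.

\begin{lem}\label{lem:gallagher}
There is $\delta_0=\delta_0(n)\in(0,1/2)$ such that, with $Z=M^{\delta_0}$ and $M$ large,
\[\sum_{\|\xi\|\le Z}|a(\xi)-1_{\xi=1}|\le\frac13.\]
\end{lem}

\begin{proof}
Consider the principal ideals $(x)$ coprime to $\fq_\xi$, with $x\in K$ totally positive and congruent to $1$ modulo $\ff$. The character $(x)\mapsto\xi_\infty(x)\xi_f(x)$ of this group has exactly $h_\ff$ extensions to a Hecke character $\chi$ of $K$ modulo $\fq_\xi$. Each such $\chi$ determines $\xi$. Summing over the extensions detects the principal ray class, so \eqref{eq:deuring} gives
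\begin{equation}\label{eq:aS}
a(\xi)=\frac{\overline{\xi_\infty(M)}}{|G^{\rm ab}|}\sum_\chi\sum_\vartheta\overline\vartheta(\sigma)\,S\big(\vartheta\cdot(\chi\circ\Nm_{E/K})\big)+O(X^{-1/3}).
\end{equation}
Here, for a Hecke character $\chi'$ of $E$, taken primitive,
\[S(\chi')=\sum_\fA\frac{\Lambda(\fA)\chi'(\fA)}{\Nm\fA}\,\omega\Big(\log\frac{\Nm\fA}X\Big).\]
The error in \eqref{eq:aS} accounts for prime powers and for primes of relative degree at least $2$.

The characters $\chi'$ in \eqref{eq:aS} have analytic conductor $O(Z^n)$. Put $W(s)=\int\omega(y)e^{sy}\,dy$, which decays rapidly in vertical strips. Mellin inversion and a shift of the contour to $\Re s=-1/4$ give
\begin{equation}\label{eq:explicit}
S(\chi')=\sum_{s_0}W(s_0-1)X^{s_0-1}-\sum_\rho W(\rho-1)X^{\rho-1}+O(X^{-1/2}),
\end{equation}
where $s_0$ runs over the poles and $\rho$ over the nontrivial zeros of $L(s,\chi')$. For small $\delta_0$, the errors in \eqref{eq:aS} and \eqref{eq:explicit} sum to $o(1)$ over $\xi$.

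Since $\xi_\infty(e^{1/d})=1$, the restriction of $\xi_\infty$ to the positive scalars is $s\mapsto s^{idt}$ with $t\in2\pi\Z$ and $t\ll Z$. Thus $\chi'=\chi''\Nm^{it}$ with $\chi''\in\mathcal F(Z_1)$, where $Z_1=Z^{2n}$.

\emph{The poles.} A pole occurs exactly when $\chi''=1$, and it lies at $1+it$. In that case $\chi\Nm^{-it}$ is trivial on norms from $L$. By the norm limitation theorem of class field theory, it is a character of $G^{\rm ab}$. Its restriction to $\langle\sigma\rangle$ is $\overline\vartheta$, so $\vartheta(\sigma)=1$ because $\sigma\in[G,G]$. By the choice of $\ff$, we also have $\xi(v,u)=(\Nm v)^{it}$. Conversely, each such $\xi$ gives exactly $|G^{\rm ab}|$ pairs $(\chi,\vartheta)$ with a pole. For $t\in2\pi\Z$, the partition of unity gives $W(it)=1_{t=0}$. The poles therefore contribute exactly $1_{\xi=1}$ to $a(\xi)$.

\emph{The zeros.} At most $[E:K]$ characters $\chi$ have the same composition with $\Nm_{E/K}$. Hence each pair $(\chi'',t)$ occurs at most $|G|$ times. The zeros of $L(s,\chi')$ are the points $\rho+it$, with $\rho$ a zero of $L(s,\chi'')$.

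There are $O(\log(Z_1(2+|y|)))$ such $\rho$ with $|\Im\rho-y|\le1$. By the decay of $W$, those with $|\Im\rho|>Z_1$ contribute $O(Z_1^{-10})$ for each $\xi$, and $o(1)$ in total. For the others we use the bound $\sum_{t\in2\pi\Z}|W(\rho-1+it)|\ll1$, which has an absolute constant. Suppose that $Z_1^{B_0}\le X^{1/2}$. By Theorem C, their total contribution is
\begin{align*}
\ll_n\sum_\rho X^{\Re\rho-1}&\le B_0\log X\int_{c_0/\log Z_1}^\infty\big(Z_1^{B_0}/X\big)^y\,dy\\
&\le2B_0\exp\Big(-\frac{c_0\log X}{2\log Z_1}\Big).
\end{align*}
Since $\log X/\log Z_1=d/(2n\delta_0)$, this contribution is at most $1/4$ when $\delta_0$ is small in terms of $n$.
\end{proof}

The lemma saves only a constant, but it does so in the $\ell^1$ norm. That allows us to remove the error entirely at small heights.

\begin{lem}\label{lem:correct}
Let $1\le Q\le Z^{1/2}$. There are coefficients $b(\xi)$, supported on $\|\xi\|\le Q$, such that $b(\overline\xi)=\overline{b(\xi)}$ and $\sum_\xi|b(\xi)-1_{\xi=1}|\le1/2$, and such that $a^*(\eta)=\sum_\xi b(\xi)a(\xi\eta)$ satisfies
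\[
a^*(\eta)=1_{\eta=1}\quad\text{for }\|\eta\|\le Q,\qquad\sum_{\|\eta\|\le Z/Q}|a^*(\eta)|\le2.
\]
\end{lem}

\begin{proof}
On functions supported on $\|\xi\|\le Q$, define an operator by
\[(\mathcal Eb)(\eta)=\sum_{\|\xi\|\le Q}b(\xi)\big(a(\xi\overline\eta)-1_{\xi=\eta}\big),\qquad\|\eta\|\le Q.\]
By Lemma \ref{lem:gallagher}, its norm on $\ell^1$ is at most $1/3$. The first condition on $a^*$ is the equation $(I+\mathcal E)b=1_{\{1\}}$. The Neumann series gives a unique solution, at $\ell^1$ distance at most $1/2$ from $1_{\{1\}}$. Since $a(\overline\xi)=\overline{a(\xi)}$, uniqueness gives the symmetry of $b$. Finally,
\[\sum_{\|\eta\|\le Z/Q}|a^*(\eta)|\le\sum_\xi|b(\xi)|\sum_{\|\eta\|\le Z}|a(\eta)|\le\frac32\cdot\frac43=2.\qedhere\]
\end{proof}

The factor $\Theta(\pi)=\sum_\xi b(\xi)\xi[\pi]$ is real and lies in $[1/2,3/2]$. We define
\begin{equation}\label{eq:Phi}
\Phi_M(\pi)=\frac{c_1\operatorname{vol}(\Gamma)}X\,\Theta(\pi)\,\psi(\pi/M)\log\Nm\pi\qquad(\pi\in\PP_1),
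\end{equation}
and $\Phi_M=0$ elsewhere. The volume is taken with respect to $dv\,du/\Nm v$. We will take $Q$ to be a small power of $M$, and the construction is then measurable in $M$.

\section{The major and minor arcs}

On the major arcs we expand an additive character in characters of $\Gamma$. The coefficients are the products $I(\eta)=I_\infty(\beta,\eta)I_f(\lambda,\eta)$, where
\begin{align*}
I_\infty(\beta,\eta)&=\int_{V^+}\psi(v)e(\ip\beta v)\overline{\eta_\infty(v)}\,dv,\\
I_f(\lambda,\eta)&=\int_Ue(\ip\lambda u)\overline{\eta_f(u)}\,du.
\end{align*}

\begin{lem}\label{lem:gauss}
Uniformly in $\beta$, $\lambda$ and $\eta$, we have
\[I(\eta)\ll\|\eta\|^{-1/3},\qquad g(\lambda)\ll(\ord\lambda)^{-1/3}.\]
If $|\tau_\eta|\ge2|\beta|+1$, then $I_\infty(\beta,\eta)\ll_j|\tau_\eta|^{-j}$ for every $j\ge1$.
\end{lem}

\begin{proof}
Put $\fr=\den\lambda$ and $\mathfrak m=\fr\cap\ff$. If $I_f\ne0$, then $\eta_f$ is defined modulo $\mathfrak m$, so $\Nm\fr\gg\Nm\fq_\eta$. In that case Parseval's identity on $\OO/\mathfrak m$ gives
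\[\sum_{\mathfrak m\lambda'=0}|I_f(\lambda',\eta)|^2=\frac{\Nm\mathfrak m\,\varphi(\ff)}{\varphi(\mathfrak m)},\]
where $\varphi$ is Euler's function. The summand is constant on the orbit $U\lambda$, which has $\gg\varphi(\fr)$ elements. Hence
\[|I_f(\lambda,\eta)|^2\ll\Nm\fr/\varphi(\fr)^2\ll(\Nm\fr)^{-2/3}.\]
For $\eta=1$ this gives the bound on $g$.

The phase in $I_\infty$ is $\ip\beta v-\ip{\tau_\eta}{\log v}$. Its second derivative in a direction $w$ is $\ip{\tau_\eta}{w^2/v^2}$. Take a unit vector $w$ supported at a place where $\tau_\eta$ is largest, with $\tau_\eta w^2$ real. Since $|v-1|\le1/10$, this derivative has absolute value at least $|\tau_\eta|/2$. Van der Corput's second derivative test \cite[Chapter VIII]{Stein} on lines parallel to $w$ gives $I_\infty\ll(1+|\tau_\eta|)^{-1/2}$, and the bound on $I$ follows. If $|\tau_\eta|\ge2|\beta|+1$, the gradient of the phase has size $\asymp|\tau_\eta|$, and repeated integration by parts gives the last claim.
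\end{proof}

For the minor arcs, fix a smooth $\psi_1$, compactly supported in $V^+$ and equal to $1$ on the support of $\psi$. Put
\[
S_\vartheta(\theta)=\sum_{x\in\OO}\psi_1(x/M)e(\ip\theta x)\sum_{\Nm_{E/K}\fA=(x)}\Lambda(\fA)\vartheta(\fA).
\]
The following estimate is proved in Section \ref{sec:vino}.

\begin{prop}\label{prop:vino}
There is $B_1=B_1(n)\ge1$ with the following property. Fix $0<\delta<1/B_1$ and put $Y=M^\delta$. If $M$ is large and $|S_\vartheta(\theta)|>X/Y$, then $\theta\in\fM_M(Y^{B_1})$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:primes} assuming Proposition \ref{prop:vino}]
Set
\[Q=M^{3\kappa},\qquad Y=Q^{2d+2},\qquad P=Y^{B_1+1}.\]
Choose $\kappa=\kappa(n)$ so small that $P\le M^{1/20}$ and $QP^{d+2}\le Z$. Define $\Phi_M$ by \eqref{eq:Phi}.

\emph{The major arcs.} Let $\theta=\lambda+\beta/M$ with $r=\ord\lambda\le P$ and $|\beta|\le P$. Let $\widetilde f$ be the function on $\Gamma$ obtained by summing
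\[f(v,u)=\Nm v\,\psi(v)\,e(\ip\beta v)\,e(\ip\lambda u)\]
over the cosets of $\Delta$. It is smooth in $v$ and depends on $u$ only modulo $r\ff$. It therefore has the absolutely convergent expansion
\[\widetilde f=\operatorname{vol}(\Gamma)^{-1}\sum_{\fq_\eta\mid r\ff}I(\eta)\,\eta.\]
On the support of $\psi$ we have $\omega(\log\Nm v+j)=1_{j=0}$ for $j\in\Z$. For $\pi\in\PP_1$ of norm $\asymp X$, it follows that
\[\omega\Big(\log\frac{\Nm\pi}X\Big)\widetilde f(\pi/M,\pi)=\frac{\Nm\pi}X\sum_{\varepsilon\in\mathcal U}\psi(\varepsilon\pi/M)e(\ip\theta{\varepsilon\pi}).\]
Multiplying by $\Theta(\pi)\log\Nm\pi/\Nm\pi$ and summing over $\PP_1/\mathcal U$, we find
\[\widehat\Phi_M(\theta)=\sum_{\fq_\eta\mid r\ff}I(\eta)a^*(\eta).\]

We split this sum by height. By Lemma \ref{lem:correct}, the terms with $\|\eta\|\le Q$ contribute exactly $I(1)=g(\lambda)\widehat\psi(\beta)$. By Lemmas \ref{lem:correct} and \ref{lem:gauss}, those with $Q<\|\eta\|\le Z/Q$ contribute $O(Q^{-1/3})$. In the remaining terms $1+|\tau_\eta|>P^2$, there are at most $P^d$ choices of $\eta_f$, and $|a^*(\eta)|\le\frac32a(1)\le2$. By the rapid decay of $I_\infty$, they contribute $O(1/P)$. Thus
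\begin{equation}\label{eq:major}
\widehat\Phi_M(\lambda+\beta/M)=g(\lambda)\widehat\psi(\beta)+O(M^{-\kappa}).
\end{equation}

\emph{The minor arcs.} Let $\theta\notin\fM_M(P)$ and $\|\xi\|\le Q$. Consider
\begin{equation}\label{eq:twisted}
\sum_{\pi\in\PP_1}\xi[\pi]\psi(\pi/M)e(\ip\theta\pi)\log\Nm\pi.
\end{equation}
We use \eqref{eq:deuring} to pass to ideals of $E$, at a cost of $O(X^{2/3})$.

The finite part of $\xi[x]$, including the condition $x\equiv1\bmod\ff$, is periodic modulo $\fq_\xi$ and bounded by $1$. It is therefore a sum of $O(Q)$ additive characters of order $O(Q)$, with coefficients bounded by $1$. For the infinite part, Fourier inversion gives
\[\xi_\infty(v)\psi(v)=\psi_1(v)\int_Vk(w)e(\ip wv)\,dw,\qquad k(w)\ll_j\min\big(1,(Q/|w|)^j\big).\]
The range $|w|>Q^2$ contributes $O(X/Q)$. Hence \eqref{eq:twisted} is
\[\ll X/Q+Q^{2d+1}\max_{\vartheta,\theta'}|S_\vartheta(\theta')|,\]
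where $\theta'-\theta\in\fM_M(Q^2)$. No such $\theta'$ lies in $\fM_M(Y^{B_1})$, so Proposition \ref{prop:vino} bounds \eqref{eq:twisted} by $O(X/Q)$. As $\sum_\xi|b(\xi)|\le3/2$, we obtain
\begin{equation}\label{eq:minor}
\widehat\Phi_M(\theta)\ll1/Q\qquad(\theta\notin\fM_M(P)).
\end{equation}
This proves (2).

For (1), we may use \eqref{eq:major} unless $\ord\lambda>P$ or $M|\beta|>P$. In that case the proposed main term is $O(P^{-1/3})$. Moreover $\lambda+\beta\notin\fM_M(P)$, because distinct points of order at most $M^{1/4}$ are $\gg M^{-1/2}$ apart. So (1) follows from \eqref{eq:minor}.
\end{proof}

\section{Type I and Type II sums}\label{sec:vino}

It remains to prove Proposition \ref{prop:vino}. We use Vinogradov's method; related estimates appear in \cite{Mit} for $E=K$ and in \cite{Kane} for $K=\Q$. Lift $\theta$ to $V$, and fix a $\Z$-basis $e_1=1,e_2,\dots,e_d$ of $\OO$.

\begin{lem}\label{lem:criterion}
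Let $w_1,\dots,w_d\in\OO$ be linearly independent over $\Q$. If $|w_j|\le Y^{O(1)}$ and $\|\ip\theta{w_j}\|\le Y^{O(1)}/M$ for all $j$, then $\theta\in\fM_M(Y^{O(1)})$.
\end{lem}

\begin{proof}
Let $r\le Y^{O(1)}$ be the index in $\OO$ of the lattice spanned by the $w_j$. By Cramer's rule, each $re_i$ is an integer combination of the $w_j$ with coefficients of size at most $Y^{O(1)}$. Thus $r\theta$ is within $Y^{O(1)}/M$ of $\OO^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vino}]
For an ideal $\fa$ of $\OO$, put
\[f(\fa)=\sum_{(x)=\fa}\psi_1(x/M)e(\ip\theta x).\]
This is bounded, and it vanishes unless $\Nm\fa\asymp X$. Let $Y_1=Y^{5d}$. On ideals of $E$ of norm greater than $Y_1$, Vaughan's identity reads
\[\Lambda=\mu_{\le Y_1}*\log\Nm-\mu_{\le Y_1}*\Lambda_{\le Y_1}*1+\mu_{>Y_1}*\Lambda_{>Y_1}*1,\]
where the subscripts restrict the norm. Insert this into $S_\vartheta(\theta)=\sum_\fA\Lambda(\fA)\vartheta(\fA)f(\Nm_{E/K}\fA)$. One of the three terms contributes at least $X/(3Y)$ in absolute value.

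\textbf{Case 1.} The third term is large. Grouping ideals by their relative norms, we get
\[\Big|\sum_{\Nm\fa,\Nm\fb>Y_1}\alpha(\fa)\beta(\fb)f(\fa\fb)\Big|\gg X/Y,\]
with coefficients of size at most $X^{o(1)}$. At the cost of a factor $O(\log X)$, restrict $\fa$ to one ideal class and to a dyadic range $\Nm\fa\asymp M_1^d$. Put $M_2=M/M_1$, so that $M_1,M_2\gg Y^5$.

Fix an integral ideal $\fc$ in the inverse class, and put $m=\Nm\fc$. For each $\fa$, choose a generator $a$ of $\fa\fc$ whose conjugates all have size $\asymp M_1$. The pairs $(\fb,x)$ with $(x)=\fa\fb$ correspond to the nonzero $b\in m\fc^{-1}\subseteq\OO$, through $x=ab/m$ and $\fb=(b/m)\fc$. Only $|b|\ll M_2$ contribute.

We remove $\psi_1$ by Fourier inversion, discarding the frequencies of size greater than $Y$. This gives $\theta'$ with $|\theta'-\theta|\le Y/M$, and coefficients bounded by $1$, such that
\[\Big|\sum_{|a|\ll M_1}\sum_{|b|\ll M_2}\alpha'(a)\beta'(b)e\big(\ip{\theta'}{ab}/m\big)\Big|\ge X/Y^2.\]
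Fix $j$, and split the two ranges into lines $a=a_0+k$ and $b=b_0+le_j$ with $k,l\in\Z$. There are $O(M^{d-1})$ pairs of lines. One of them therefore gives a sum as in Lemma \ref{lem:bilinear}, with $\gamma=\ip{\theta'}{e_j}/m$, of size $\gg M/Y^2$.

By Dirichlet's theorem there are coprime $s_j,r_j$ with $1\le r_j\le M/Y^5$ and $|r_j\gamma-s_j|\le Y^5/M$. Lemma \ref{lem:bilinear} forces $r_j\le Y^5$. Hence $\|\ip\theta{r_je_j}\|\ll Y^6/M$ for every $j$, and Lemma \ref{lem:criterion} applies.

\textbf{Case 2.} One of the first two terms is large. Then there are $i\in\{0,1\}$ and $\fA$ with $\Nm\fA\le Y_1^2$ such that
\begin{equation}\label{eq:typeI}
\Big|\sum_\fB\vartheta(\fB)(\log\Nm\fB)^if\big(\Nm_{E/K}(\fA\fB)\big)\Big|\ge XY^{-O(1)}.
\end{equation}
Let $\mathfrak F$ be the finite conductor of $\vartheta$. We may restrict $\fB$ to one narrow ray class modulo $\mathfrak F$, on which $\vartheta$ is constant. Fix an integral representative $\fB_0$. Then $\fB=y\fB_0$, where $y\in1+\mathfrak F\fB_0^{-1}$ is totally positive and is determined up to the group $\mathcal U_E$ of totally positive units congruent to $1$ modulo $\mathfrak F$. Since the sum is nonzero, $\Nm_{E/K}(\fA\fB_0)$ is principal. Choose a generator $a$ whose conjugates all have size $\asymp M_1$, where $1\le M_1\le Y^{O(1)}$.

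By the unit theorem, there is a smooth function $\varrho\ge0$ on $(E\otimes\R)^+$ with $\sum_{\varepsilon\in\mathcal U_E}\varrho(\varepsilon y)=1$, which is invariant under positive scalars and compactly supported modulo them. Up to a constant factor, the restricted sum is
\[
\sum_{\varepsilon\in\OO^\times}\sum_y\varrho(y)\big(\log\Nm(y\fB_0)\big)^i\,\psi_1\Big(\frac{\varepsilon a\Nm_{E/K}y}M\Big)e\big(\ip\theta{\varepsilon a\Nm_{E/K}y}\big).
\]
On the support of $\varrho$, all conjugates of $y$ have comparable size. Thus only $O(1)$ units $\varepsilon$ contribute, and they have bounded conjugates. We select one that contributes at least $XY^{-O(1)}$ and absorb it into $a$.

Put $k=[E:K]$ and $M_2=(M/M_1)^{1/k}$. What remains is a sum of $e(\ip\theta{a\Nm_{E/K}y})$ over a fixed lattice coset. Its weight is smooth, supported in $|y|\ll M_2$, of size $O(\log M)$, and has gradient $O(M_2^{-1}\log M)$.

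The $k$th powers span $K$ over $\Q$, as one sees by taking finite differences of $x^k$. So we may fix $y_1,\dots,y_d\in\OO\cap\mathfrak F$ whose $k$th powers are linearly independent over $\Q$. For each $j$, split the sum into $O(M_2^{dk-1})$ lines $y+ly_j$ with $l\in\Z$. On each line the phase is a polynomial in $l$ of degree at most $k$, in which $l^k$ has coefficient $\ip\theta{ay_j^k}$.

As $M_2^{dk}\le X$, partial summation gives a line and an interval of length $O(M_2)$ on which the unweighted sum is at least $M_2Y^{-O(1)}$ in absolute value. By Lemma \ref{lem:weyl}, there is a positive integer $r_j\le Y^{O(1)}$ with
\[\|\ip\theta{r_jay_j^k}\|\le Y^{O(1)}M_2^{-k}\le Y^{O(1)}/M.\]
Lemma \ref{lem:criterion}, with $w_j=r_jay_j^k$, finishes the proof.
\end{proof}

\section{Large sets without shifted prime differences}\label{sec:lower}

We close with the last assertion of Theorem \ref{thm:rec} and the example mentioned after it.

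Suppose that $C\not\subseteq[G,G]$. Since $[G,G]$ is normal, it is disjoint from $C$. By Artin reciprocity, a totally positive prime element congruent to $1$ modulo $\ff$ has trivial Frobenius in $G^{\rm ab}$, so it does not belong to $\PP$. Hence $A=\{x\in\ff:|x|\le N\}$ has no difference in $\PP-1$, and $D_\PP(N)\gg N^d$. This completes the proof of Theorem \ref{thm:rec}.

Now let $K$ be real quadratic, with discriminant $d_K$ and associated even character $\chi_K$. Take $A=d_K\Z\cap[0,N]$. For $x,x'\in A$, the integer $m=x-x'+1$ satisfies $\chi_K(|m|)=1$. Thus $|m|$ is not an inert prime, and $m$ is not a prime element of $\OO$. When $C\subseteq[G,G]$, we conclude that
\[N\ll D_\PP(N)\ll N^{2-c}.\]

\end{document}
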